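\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
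\DeclareMathOperator{\loc}{loc}

\begin{document}

\title[The ETNC for CM elliptic curves in positive rank]{On the Equivariant Tamagawa Number Conjecture for CM elliptic curves in positive rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with complex multiplication by the ring of integers of $K$, and let $p\geq 5$ split in $K$. We prove the $p$-part of the Equivariant Tamagawa Number Conjecture for $E$, with integral non-commutative coefficients, over every finite Galois layer of $\Q(E[p^\infty])$, after removing a finite set of characters which does not depend on the layer. The Mordell--Weil ranks involved may be arbitrarily large. The result comes from a $\zeta$-isomorphism over the Iwasawa algebra of the whole tower which has the specialisation predicted by Fukaya and Kato at all but finitely many irreducible Artin representations. Neither the $\mathfrak{M}_H(G)$-Conjecture nor any hypothesis on $p$-adic heights is used.
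\end{abstract}
\maketitle

\section{Introduction}

For an elliptic curve $E/\Q$ and a finite Galois extension $F/\Q$, the Equivariant Tamagawa Number Conjecture (ETNC) of Burns and Flach \cite{BF} refines the Birch and Swinnerton-Dyer formula by congruences between the leading terms of the Artin twists of $L(E,s)$. Fukaya and Kato \cite{FK} predict that along a $p$-adic Lie extension all these congruences come from a single $\zeta$-isomorphism. The first non-commutative test case is a CM elliptic curve over $F_\infty=\Q(E[p^\infty])$, where $p$ splits in the CM field $K$.

This case motivated Venjakob's work \cite{Ven} on local $\epsilon$-isomorphisms of rank one. Together with \cite{BoV} and the descent theory of \cite{BV}, it yields the $p$-part of the ETNC for subfields of $F_\infty$ under three hypotheses \cite[Thm.\ 4.2]{Ven}: the $\mathfrak{M}_H(G)$-Conjecture, a formula comparing $p$-adic with complex leading terms, and the non-degeneracy of $p$-adic heights. The last two concern the twists which vanish at $s=1$, and root numbers can force infinitely many of those.

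Unconditional results are known in the following directions. Burungale and Flach \cite{BuF} treat CM abelian varieties of analytic rank zero at all primes. For a CM curve of analytic rank one over $\Q$, Rubin \cite{Ru92} related elliptic units to rational points. His formula was extended to other self-dual Hecke characters, up to algebraic factors, in \cite{BDP}; see also \cite{LVW}. The corresponding conjecture of Perrin-Riou \cite{PR93} on Beilinson--Kato elements is treated at good primes in \cite{BPS,BSTW}. For curves without CM over dihedral fields we refer to \cite{BMW,CS}. In the tower $F_\infty$, however, the vanishing twists are wildly ramified at $p$. Moreover they are congruent to twists which do not vanish, so that a formula with an unknown factor, even a unit, does not give the ETNC.

Let $\psi$ be the Gr\"ossencharacter of $E$. We call a finite order character $\chi$ of $G_K$ \emph{regular} if each Galois conjugate $\chi'$ of $\chi$ satisfies one of the following conditions:
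\begin{itemize}
\item $L(\psi\chi',1)\neq 0$;
\item $\chi'$ is a ring class character and $L(\psi\chi',s)$ has a simple zero at $s=1$.
\end{itemize}
Our main result (Theorem \ref{noncomm}) concerns any finite abelian extension $L$ of $K$ which is Galois over $\Q$, with group $G$. If $e\in\Q[G]$ is the idempotent of the regular characters, then \emph{the $p$-part of the ETNC holds for the motive $e\,h^1(E/L)(1)$ and the order $e\Z[G]$}. In the tower $F_\infty$ only finitely many characters are not regular, and we obtain a $\zeta$-isomorphism with the predicted values at all other Artin points (Theorem \ref{tower}). When all characters of the field in question are regular, the three hypotheses above can simply be dropped (Corollary \ref{full}).

The $\zeta$-isomorphism is supplied by elliptic units and the main conjecture in the form of Johnson-Leung and Kings \cite{JLK}. The work lies in identifying its specialisations exactly. For this we follow Rubin's strategy \cite{Ru92}. We use the rank one Coleman map at a ramified base point, together with the Gross--Zagier formulae of Yuan--Zhang--Zhang \cite{YZZ} and Disegni \cite{Di1,Di2,Di3}; the factorisation of the Rankin--Selberg $p$-adic $L$-function is in the spirit of \cite{BD}. We avoid tracing normalisations through these works by showing that the remaining ambiguity is one absolute constant, which a known case determines.

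Two further inputs are proved in the appendices. The first is the non-vanishing of \emph{each} component of the $p$-adic height. Bertrand \cite{Be} proved this for a point on a CM elliptic curve, and Burungale and Disegni \cite{BD} proved it generically in anticyclotomic families. The second is the finiteness of the set of irregular characters, for which we use the averaging method of Greenberg \cite{Gr} and Rohrlich \cite{Ro1,Ro2}.

The result falls short of the whole conjecture in two respects. We say nothing at primes which do not split in $K$, nor at $2$ and $3$. We also do not treat the finitely many irregular characters, for which the ETNC contains the Birch and Swinnerton-Dyer Conjecture in higher rank. The $\mathfrak{M}_H(G)$-Conjecture is bypassed, not proved.

\section{The commutative case}\label{comm}

Throughout, $E/\Q$ has CM by $\OO_K$ and $p=\fp\bar\fp\geq 5$ splits in $K$. We fix an arbitrary isomorphism $\C\cong\Qb_p$ and omit it from the notation. Let $\Q_n$ be the layers of the cyclotomic $\Z_p$-extension of $\Q$. We write $\Gamma=\varprojlim\Gamma_n$ for its Galois group, $K_n=K\Q_n$, and $\kappa:\Gamma\to 1+p\Z_p$ for the cyclotomic character. We put $\Lambda=\Z_p[[\Gamma]]\otimes\Qb_p$, and for $\mathcal{M}\in\Lambda$ we set $\mathcal{M}'=\frac{d}{ds}\mathcal{M}(\kappa^s)|_{s=0}$. Galois characters are viewed as ideal characters by means of arithmetic Frobenius elements.

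Let $L/K$ be a finite abelian extension with group $A$. Let $S$ be a finite set of rational primes containing $p$, the bad primes of $E$ and the primes ramified in $L$, and let $\OO_S$ be the ring of $S$-integers of $K$. The ring $R=\OO_K[A]$ acts on
\[B=\Res_{L/K}E\]
and, by transposition, on the dual abelian variety $B^t$. The modules
\[T=T_pB,\qquad \Omega=H^0(B^t,\Omega^1),\qquad H_1(B^t(\C),\Z)\]
are free of rank one over $R_p=R\otimes\Z_p$, $R\otimes\Q$ and $R$, respectively. We fix generators $\omega$ and $\delta$ of the last two and put $V=T\otimes\Q$.

For a ring homomorphism $\varrho:R\to\Qb$, a subscript $\varrho$ denotes base change along $\varrho$, with scalars $\Qb$, $\C$ or $\Qb_p$ as appropriate. Frobenius elements act on the line $V_\varrho$ through a Hecke character $\varphi_\varrho$ of the form $\psi\chi$ or $\bar\psi\chi$, where $\chi$ is a character of $A$.

Put $\tr(\sum a_\sigma\sigma)=\Tr_{K/\Q}(a_1)$. Every $R$-balanced pairing with values in a field of characteristic zero is the composite of $\tr$ with a unique $R$-bilinear pairing. In this way we obtain
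\begin{itemize}
\item $\mathrm{per}(\omega,\delta)\in (R\otimes\R)^\times$ from $\Tr_{\C/\R}\int_\delta\omega$;
\item $h_\infty$ and $h_p$ on $B(K)\times B^t(K)$ from the N\'eron--Tate pairing and the canonical cyclotomic $p$-adic pairing \cite{MT}, both relative to $K$;
\item $\log_\omega(Q)\in R\otimes\Q_p$, for $Q\in B^t(K)$, from the sum of the abelian logarithms at $\fp$ and $\bar\fp$.
\end{itemize}
Here we use that $B$ has potentially good ordinary reduction at $p$. Up to a universal sign, $h_p$ is also the cohomological height of Nekov\'a\v r, see \cite[\S\S 7--8]{Ne93}, \cite[\S 11.3]{Ne06} and \cite{IW}.

\subsection{Galois cohomology}

Let $e\in\Q[A]$ be the sum of the idempotents of the regular characters of $A$. We call $\varrho$ regular if $\varrho(e)=1$. Then the order of vanishing $r_\varrho$ of $L(\varphi_\varrho,s)$ at $s=1$ is $0$ or $1$.

If $r_\varrho=1$, the theta series $g$ of $\varphi_\varrho$ is a newform of weight two and trivial character. Let $J/\Q$ be the attached abelian variety. By Faltings' isogeny theorem,
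\begin{equation}\label{isog}
(\Res_{K/\Q}B)_\varrho\cong J_g
\end{equation}
in the $\Qb$-linear isogeny category over $\Q$, where $J_g$ denotes the $g$-component of $J$. Indeed, both sides realise the representation induced from $V_\varrho$.

\begin{lem}\label{coh}
Let $\varrho$ be regular. Then $B(K)_\varrho$ and $B^t(K)_\varrho$ have dimension $r_\varrho$ and span the corresponding Bloch--Kato Selmer groups. Moreover $H^i(\OO_S,V_\varrho)=0$ for $i\neq 1$. If $r_\varrho=0$, then $\exp^*:H^1(\OO_S,V_\varrho)\to\Omega_\varrho$ is bijective. If $r_\varrho=1$, then $H^1(\OO_S,V_\varrho)=B(K)_\varrho$.
\end{lem}

\begin{proof}
For $r_\varrho=0$ the first claim is the theorem of Coates--Wiles and Rubin, in the generality of \cite[Thm.\ 1.2]{BuF}. For $r_\varrho=1$ it follows from \eqref{isog} and \cite{GZ,KL}. For weight reasons the local cohomology of $V$ vanishes, except in degree one at $p$. Hence Poitou--Tate duality gives the exact sequence
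\begin{equation}\label{PT}
0\to B(K)_\varrho\to H^1(\OO_S,V_\varrho)\xrightarrow{\exp^*}\Omega_\varrho\xrightarrow{\log} B^t(K)_\varrho^*\to H^2(\OO_S,V_\varrho)\to 0.
\end{equation}
If $r_\varrho=1$, the map $\log$ is bijective by Lemma \ref{log}.
\end{proof}

\subsection{Determinants}

By Lemma \ref{coh}, the invertible $eR_p$-module
\[\Delta=\det\nolimits^{-1}_{eR_p}\RG(\OO_S,T\otimes_R eR)\]
is a lattice in $H^1(\OO_S,eV)$. For $r_\varrho=1$ choose bases $P$ of $B(K)_\varrho$ and $Q$ of $B^t(K)_\varrho$.

\begin{defn}
The element $\eta=(\eta_\varrho)\in H^1(\OO_S,eV)\otimes\Qb_p$ is given by
\begin{align*}
\exp^*(\eta_\varrho)&=\frac{L_S(\varphi_\varrho,1)}{\mathrm{per}(\omega,\delta)_\varrho}\;\omega&&\text{if }r_\varrho=0,\\
\eta_\varrho&=\frac{L_S'(\varphi_\varrho,1)}{\mathrm{per}(\omega,\delta)_\varrho\,h_\infty(P,Q)}\,\log_\omega(Q)\,P&&\text{if }r_\varrho=1.
\end{align*}
It does not depend on $\omega$, $P$ or $Q$.
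\end{defn}

The $p$-part of the ETNC for $e\,h^1(B)(1)$ and the order $eR$ is the assertion that, for every choice of $\C\cong\Qb_p$,
\begin{equation}\label{etnc}
\eta\text{ is an }eR_p\text{-basis of }\Delta.
\end{equation}
This is Kato's form of the conjecture, see \cite[Ch.\ I, \S 2.3]{Ka93}, \cite[\S 2]{BuF} and \cite[\S 2]{BKS}. We recall the translation. Artin--Verdier duality replaces $\RG_c(\OO_S,T_pB^t)$ by $\RG(\OO_S,T)$, up to an archimedean term which is trivialised by $\delta$. The sequence \eqref{PT} identifies the fundamental line with $\Delta\otimes\Q$, the Euler factors at $S$ being accounted for by the use of $L_S$. Under this identification the leading term becomes $\eta$. Conventions for determinants can change all components with $r_\varrho=1$ by a common sign. We use the sign of \cite{BKS}, for which $\eta$ is the element in Perrin-Riou's conjecture.

\subsection{Twisting}

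The following theorem combines the main conjecture with the explicit reciprocity law.

\begin{thm}[Johnson-Leung--Kings, Kato]\label{units}
There are an $R_p$-basis $\mathbf{z}$ of $\det^{-1}_{R_p}\RG(\OO_S,T)$ and an element $(z_n)\in\Q\otimes\varprojlim H^1(\OO_{K_n,S},T)$ with the following properties.
\begin{enumerate}
\item If $H^2(\OO_S,V_\varrho)=0$, then $\mathbf{z}_\varrho=z_{0,\varrho}$.
\item For every $\varrho$ and every character $\chi$ of $\Gamma_n$,
\[\sum_{\sigma\in\Gamma_n}\chi(\sigma)^{-1}\sigma\exp^*(z_{n,\varrho})=\frac{L_S(\varphi_\varrho\chi^{-1},1)}{\mathrm{per}(\omega,\delta)_\varrho}\;\omega .\]
\end{enumerate}
\end{thm}

\begin{proof}
Choose an ideal $\ff$ such that $\ff p$ has support $S$ and $L(E[p^\infty])\subseteq K(\ff p^\infty)$. Let $\Lambda_{un}$ be the Iwasawa algebra of $K(\ff p^\infty)/K$. By \cite[Thm.\ 5.7]{JLK}, the norm compatible system of elliptic units attached to an auxiliary ideal $\fa$, divided by $N\fa-\sigma_\fa$, is a basis of the inverse determinant of the Iwasawa cohomology of $\Z_p(1)$ over $\Lambda_{un}$. The $\mu$-invariant whose vanishing is required there is not the cyclotomic one; for split $p\geq5$ it vanishes by \cite{Gi}.

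The modules $T$ and $T\otimes\Z_p[[\Gamma]]$ arise from the universal module by base change from $\Lambda_{un}$, the identification being fixed by the Betti generator. This gives $\mathbf{z}$ and $(z_n)$. The denominators are harmless, because the images of the elements $N\fa-\sigma_\fa$ generate an ideal of finite index in $R_p[[\Gamma]]$. If $H^2(\OO_S,V_\varrho)=0$, the universal complex localised at $\varrho$ is a free module of rank one in degree one, which gives (1). Statement (2) is \cite[Prop.\ 15.9]{Ka04}, up to a $p$-adic unit of $K$ which comes from our use of $\tr$ and which we absorb into $\mathbf z$ and $(z_n)$. The same descent is carried out in \cite{BuF}.
\end{proof}

Thus $\mathbf{z}_\varrho=\eta_\varrho$ when $r_\varrho=0$. In order to prove \eqref{etnc} we show that the same equality holds when $r_\varrho=1$.

\subsection{The descent}\label{descent}

Fix $\varrho$. At exactly one place $\fq\mid p$ the character $W=V_\varrho|_{G_{K_\fq}}$ is potentially unramified. There $H^1_f(K_\fq,W)=0$ and $\exp^*$ maps $H^1(K_\fq,W)$ isomorphically onto $D_{dR}(W)=\Omega_\varrho$. At the other place above $p$ one has $H^1_f=H^1$. We identify $K_\fq$ with $\Q_p$. For a finite order character $\chi$ of $\Gamma$ we put
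\[\fe(\chi)=\frac{L(W^*(1)\otimes\chi)}{\epsilon(W^*(1)\otimes\chi)\,L(W\otimes\chi^{-1})}.\]
These are the local factors at $s=0$ of the associated Weil--Deligne representations, for a fixed additive character. They are finite and non-zero, since $W$ has weight $-1$. The module $\mathbb{H}=\big(\varprojlim H^1(K_{n,\fq},T)\big)_\varrho$ is free of rank one over $\Lambda$, and $\mathbb{H}_\Gamma=H^1(K_\fq,W)$.

\begin{lem}\label{coleman}
There is a $\Lambda$-linear map $\mathrm{Col}:\mathbb{H}\to\Lambda$ such that, for all characters $\chi$ of $\Gamma_n$,
\[\mathrm{Col}(y)(\chi)\cdot\omega=\fe(\chi)\sum_{\sigma\in\Gamma_n}\chi(\sigma)^{-1}\sigma\exp^*(y_n).\]
\end{lem}

\begin{proof}
For unramified $W$, and over the whole tower $\Q_p(\mu_{p^\infty})$, this is the Coleman map which underlies the $\epsilon$-isomorphism of \cite{Ven}; see also \cite[Appendix]{Ru98}. In general write $W=W_0\otimes\nu$, with $W_0$ unramified and $\nu$ a finite order character of $G(\Q_p(\mu_{p^\infty})/\Q_p)$. Over a sufficiently high layer the cohomology groups of $W$ and $W_0$ agree, and the Galois actions differ by $\nu$. The bases of the two de Rham modules differ by a Gauss sum which does not depend on $\chi$. So the formula for $W$ at $\chi$ is a constant multiple of the formula for $W_0$ at $\chi\nu^{-1}$. Note here that $W^*(1)\otimes\chi=W_0^*(1)\otimes\chi\nu^{-1}$.
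\end{proof}

From now on let $\varrho$ be regular with $r_\varrho=1$, and let $g$ and $J$ be as in \eqref{isog}. By self-duality, $W^*(1)$ is the ordinary subrepresentation at $p$ of the Galois representation of $g$. By \cite{FH} we can choose an imaginary quadratic field $K'$, with quadratic character $\nu$, such that $p$ and all primes dividing the level of $g$ split in $K'$ and $L(g\otimes\nu,1)\neq 0$. Put
\[\mathcal{L}(\chi,s)=L_{\{p\}}(g\otimes\chi^{-1},s)\,L_{\{p\}}(g\otimes\nu\chi^{-1},s),\]
where the subscript indicates that the Euler factor at $p$ is removed.

\begin{thm}[Yuan--Zhang--Zhang, Disegni]\label{GZ}
There are $C\in\C^\times$ and $\mathcal{L}_p\in\Lambda$ such that $\mathcal{L}_p(\chi)=C\fe(\chi)^2\mathcal{L}(\chi,1)$ for all $\chi$ of finite order. Furthermore there are $P_1\in J(K')_g$, $P_2\in J^t(K')_g$ and $Z\in\C^\times$ such that
\[\langle P_1,P_2\rangle_\infty=c_1\,Z\cdot C\fe(1)^2\mathcal{L}'(1,1),\qquad \langle P_1,P_2\rangle_p=c_2\,Z\cdot\mathcal{L}_p',\]
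with absolute constants $c_1,c_2\in\Q^\times$.
\end{thm}

The first statement is \cite[Thm.\ A]{Di2}. The complex formula is \cite[Thm.\ 1.2]{YZZ}. The $p$-adic one is \cite[Thm.\ B]{Di1}, in the corrected form of \cite[Thm.\ B]{Di2}; the condition on the ramification of the ring class character imposed there is removed in \cite[Thm.\ B]{Di3}. These results allow $J$ to have potentially good ordinary reduction. In the notation of \cite[\S 1.2]{Di2}, $Z$ is the product $Q$ of the local toric integrals divided by the factor $e_p$, for parametrisations with $Q\neq0$. What matters is that the same $Z$ occurs in both formulae. We shall not need the values of $c_1$ and $c_2$.

Let
\[\theta=h_p(P,Q)/h_\infty(P,Q).\]
The denominator is non-zero because the N\'eron--Tate pairing is non-degenerate. Hence Proposition \ref{height} shows that
\begin{equation}\label{theta}
\theta\neq 0.
\end{equation}
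The two height pairings obey the same rules under homomorphisms, restriction of scalars and extension of the base field. Moreover $J(K')_g=J(\Q)_g$ by \cite{KL}. So by \eqref{isog} the number $\theta$ is also the quotient of the two left hand sides in Theorem \ref{GZ}, that is,
\begin{equation}\label{ratio}
\mathcal{L}_p'=\frac{c_1}{c_2}\,\theta\, C\,\fe(1)^2\,L'_{\{p\}}(g,1)\,L_{\{p\}}(g\otimes\nu,1).
\end{equation}

\begin{prop}\label{key}
There is an absolute constant $c\in\Q^\times$ with the following property. Let $\varrho$ be regular with $r_\varrho=1$. Let $x=(x_n)\in\big(\varprojlim H^1(\OO_{K_n,S},T)\big)_\varrho$ and $\Pi\in\C^\times$ satisfy
\begin{equation}\label{rec}
\sum_{\sigma\in\Gamma_n}\chi(\sigma)^{-1}\sigma\exp^*(x_n)=\frac{L_S(\varphi_\varrho\chi^{-1},1)}{\Pi}\;\omega
\end{equation}
for all $n$ and all characters $\chi$ of $\Gamma_n$. Then
\[x_0=c\,\frac{L_S'(\varphi_\varrho,1)}{\Pi\,h_\infty(P,Q)}\,\log_\omega(Q)\,P.\]
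\end{prop}

\begin{proof}
Put $\mathcal{M}=\mathrm{Col}(\loc_\fq x)$, so that
\[\mathcal{M}(\chi)=\fe(\chi)L_S(g\otimes\chi^{-1},1)/\Pi.\]
Now apply Theorem \ref{units} and Lemma \ref{coleman} to the field $LK'$, a suitable set $S_1\supseteq S$ and the twist of $\varphi_\varrho$ by $\nu$. This twist does not change $W$, because $p$ splits in $K'$. We obtain $\mathcal{M}_1\in\Lambda$ and $\Pi_1\in\C^\times$ with
\[\mathcal{M}_1(\chi)=\fe(\chi)L_{S_1}(g\otimes\nu\chi^{-1},1)/\Pi_1 .\]
Let $\mathcal{E}\in\Lambda$ interpolate the product of the Euler polynomials of $g$ at $S\setminus\{p\}$ and of $g\otimes\nu$ at $S_1\setminus\{p\}$. Comparing values at all characters of finite order gives
\[\mathcal{E}\,\mathcal{L}_p=C\,\Pi\,\Pi_1\,\mathcal{M}\,\mathcal{M}_1 .\]
We have $\mathcal{M}(1)=\mathcal{L}_p(1)=0$ and $\mathcal{M}_1(1)\neq0$. Differentiating and inserting \eqref{ratio}, we find
\begin{equation}\label{derivative}
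\mathcal{M}'=\frac{c_1}{c_2}\,\theta\,\fe(1)\,\frac{L_S'(g,1)}{\Pi}.
\end{equation}

Since $L(g,1)=0$, we have $\loc_\fq x_0=0$. Hence
\[\loc_\fq x=\frac{\gamma-1}{\log_p\kappa(\gamma)}\,y\]
for some $y\in\mathbb{H}$, where $\gamma$ is a topological generator of $\Gamma$. Lemma \ref{coleman} gives $\mathcal{M}'\omega=\fe(1)\exp^*(y_0)$. On the other hand, Rubin's formula (\cite[Thm.\ 3.2]{Ru94}, \cite[Prop.\ 11.3.14]{Ne06}) states that $h_p(x_0,Q)$ is, up to a universal sign, the local Tate pairing of $y_0$ with $\loc_\fq Q$. The other place above $p$ does not contribute, since the ordinary quotient of $V_\varrho$ is zero there. By the definition of $\exp^*$ and by \eqref{derivative},
\[h_p(x_0,Q)=\pm\,\fe(1)^{-1}\mathcal{M}'\log_\omega(Q)=\pm\frac{c_1}{c_2}\,\theta\,\frac{L_S'(g,1)}{\Pi}\log_\omega(Q).\]
By Lemma \ref{coh} we can write $x_0=aP$, and then the left hand side equals $a\,\theta\, h_\infty(P,Q)$. By \eqref{theta} we may cancel $\theta$. This proves the claim with $c=\pm c_1/c_2$.
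\end{proof}

\begin{lem}\label{one}
We have $c=1$.
\end{lem}

\begin{proof}
As $c$ is absolute, we may take for $E$ any CM curve of analytic rank one over $\Q$, for $p$ a prime of good ordinary reduction, and $L=K$. Let $\omega$ be the N\'eron differential, $\Pi$ the real period and $P=Q\in E(\Q)$ a point of infinite order. For $a\in\OO_K$ the N\'eron--Tate pairing satisfies $\langle aP,P\rangle_K=\Tr(a)\langle P,P\rangle_\Q$. Hence $h_\infty(P,P)=\langle P,P\rangle_\Q$. In the same way $\log_\omega(P)$ is the usual logarithm over $\Q_p$.

The Beilinson--Kato elements $z^{BK}_n$, restricted to $K_n$, satisfy \eqref{rec} by \cite[Thm.\ 12.5]{Ka04}. So Proposition \ref{key} gives
\[z_0^{BK}=c\,\frac{L_S'(E,1)}{\Pi\,\langle P,P\rangle_\Q}\,\log_\omega(P)\,P .\]
The same formula with $c=1$ is Perrin-Riou's conjecture. At a good ordinary prime with non-zero $p$-adic height it is a known consequence of \cite{GZ} and \cite{PR87}, see \cite[\S 3]{PR93}, \cite{Bu} and \cite{BKS}. The height is non-zero here by \cite{Be}.
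\end{proof}

We can now conclude.

\begin{thm}\label{main}
For every finite abelian extension $L/K$ we have $e\mathbf{z}=\eta$. In particular the $p$-part \eqref{etnc} of the ETNC holds for $e\,h^1(B)(1)$ and the order $e\OO_K[A]$.
\end{thm}

\begin{proof}
For regular $\varrho$ we have $\mathbf{z}_\varrho=z_{0,\varrho}$ by Lemma \ref{coh} and Theorem \ref{units}(1). This equals $\eta_\varrho$ by Theorem \ref{units}(2) if $r_\varrho=0$, and by Proposition \ref{key} and Lemma \ref{one} if $r_\varrho=1$. The element $e\mathbf{z}$ is a basis of $\Delta$, because cohomology complexes and determinants commute with the base change $R_p\to eR_p$.
\end{proof}

\section{The non-commutative case}

Now suppose that $L$ is Galois over $\Q$, and put $G=G(L/\Q)$. Conjugation by an element of $G\setminus A$ carries $\psi$ to $\bar\psi$. It therefore carries $L(\psi\chi,s)$ to a function with the same order of vanishing at $s=1$ as $L(\psi\chi^{-1},s)$. Hence it preserves regularity, and $e$ is central in $\Q[G]$.

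For an order $\mathfrak{A}$ acting on a motive, the ETNC compares two classes in the relative $K$-group $K_0(\mathfrak{A}\otimes\Z_p,\Qb_p)$, see \cite{BF}. One is the Euler characteristic of compactly supported cohomology, trivialised by periods, heights and the comparison maps. The other is the boundary of the equivariant leading term. The $p$-part of the conjecture says that the resulting obstruction class vanishes for every choice of $\C\cong\Qb_p$.

\begin{thm}\label{noncomm}
Let $L/K$ be finite abelian and Galois over $\Q$, and let $p\geq5$ split in $K$. Then the $p$-part of the ETNC holds for $e\,h^1(E/L)(1)$ and the order $e\Z[G]$.
\end{thm}

\begin{proof}
The abelian variety $\Res_{L/\Q}E=\Res_{K/\Q}B$ carries an action, defined over $\Q$, of the crossed product of $\OO_K$ with $G$. Its cohomology complex and all maps entering the trivialisation are equivariant for this action. Since $p$ splits, $\OO_K\otimes\Z_p$ has two primitive idempotents $e_\fp$ and $e_{\bar\fp}$, and the elements of $G\setminus A$ interchange them. So for every module $X$ over the $p$-completed crossed product there is a functorial isomorphism
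\begin{equation}\label{ind}
X\cong\Z_p[G]\otimes_{\Z_p[A]}e_\fp X .
\end{equation}
Thus the trivialised complex over $e\Z_p[G]$ is induced from the $\fp$-component of the trivialised complex over $eR_p=e\Z_p[A]\times e\Z_p[A]$.

The same argument applies to the realisations which define the Euler factors. Hence the $\rho$-component of the $G$-equivariant $L$-function is the product of the corresponding Hecke $L$-functions over the constituents of $\rho|_A$. This says that its leading term is the image of the commutative leading term under induction $K_1(\Qb_p[A])\to K_1(\Qb_p[G])$.

Consequently the obstruction class for $e\Z[G]$ is the image of the $\fp$-component of the class for $eR$ under
\[K_0(e\Z_p[A],\Qb_p)\to K_0(e\Z_p[G],\Qb_p).\]
The latter class vanishes by Theorem \ref{main}.
\end{proof}

\begin{cor}\label{full}
Let $F/\Q$ be a finite Galois extension such that $FK/K$ is abelian and all characters of $G(FK/K)$ are regular. Then the $p$-part of the ETNC holds for $(E,\Z[G(F/\Q)])$, and the cyclotomic $p$-adic height pairing on $E(F)\otimes\Q_p$ is non-degenerate.
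\end{cor}

\begin{proof}
For $L=FK$ we have $e=1$. The ETNC passes to quotients of $G$ by \cite[\S 4.4]{BF}. The pairing on $E(L)=B(K)$ is non-degenerate by \eqref{theta}, and this property passes to the invariants under $G(L/F)$.
\end{proof}

\section{The division tower}

Let $F_\infty=\Q(E[p^\infty])$ and $\mathcal{G}=G(F_\infty/\Q)$. The field $F_\infty$ contains $K$, and $\mathcal{A}=G(F_\infty/K)$ is abelian. Let $S$ consist of $p$ and the bad primes of $E$. We write $\mathbb{T}_E$ for the deformation of $T_pE$ over the Iwasawa algebra $\Lambda(\mathcal{G})$, and $\mathbf{d}$ for the determinant functor of \cite{FK}.

\begin{thm}\label{tower}
There is an isomorphism
\[\zeta:\mathbf{1}_{\Lambda(\mathcal{G})}\to\mathbf{d}_{\Lambda(\mathcal{G})}\big(\RG_c(\Z[1/S],\mathbb{T}_E)\big)^{-1}\]
with the following property. For all but finitely many irreducible Artin representations $\rho$ of $\mathcal{G}$, the rank conjecture holds for the twist of $E$ by $\rho$, its Selmer group is spanned by rational points, and the specialisation of $\zeta$ at $\rho$ is the isomorphism defined by the complex leading term. Moreover, as $L$ runs through the finite Galois layers of $F_\infty$ containing $K$, the algebra $(1-e)\Q[G]$ omitted in Theorem \ref{noncomm} has bounded dimension.
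\end{thm}

\begin{proof}
Choose the generators $\delta$ compatibly in $L$. By their construction, the bases $\mathbf{z}$ are then the specialisations of one basis over $\OO_K\otimes\Lambda(\mathcal{A})$. Pass to compactly supported cohomology by duality, take the $\fp$-component and induce it to $\Lambda(\mathcal{G})$ by means of \eqref{ind}. This defines $\zeta$. Its specialisation at $\rho$ is the product of the commutative specialisations at the constituents of $\rho|_{\mathcal{A}}$. If these constituents are regular, the assertions at $\rho$ follow from Lemma \ref{coh} and Theorem \ref{main}. By Theorem \ref{finite}, only finitely many characters of $\mathcal{A}$ are not regular.
\end{proof}

For $F\subset F_\infty$, Corollary \ref{full} is the conclusion of \cite[Thm.\ 4.2]{Ven}, obtained from a condition on orders of vanishing of complex $L$-functions alone. The $\mathfrak{M}_H(G)$-Conjecture does not arise, because we never localise $\Lambda(\mathcal{G})$ at the canonical Ore set.

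\appendix

\section{$p$-adic heights and transcendence}

We keep the notation of Section \ref{comm}. We use the $p$-adic version of W\"ustholz's analytic subgroup theorem, due to Matev and to Fuchs and Pham \cite{FP}:

\smallskip
\noindent\emph{Let $\mathbb{G}$ be a commutative algebraic group over $\Qb$, let $x\in\mathbb{G}(\Qb)$ lie in the domain of the $p$-adic logarithm, and let $\lambda$ be a $\Qb$-linear form on $\Lie\mathbb{G}$ with $\lambda(\log x)=0$. Then $x$ lies in an algebraic subgroup $H$ such that $\lambda$ vanishes on $\Lie H$.}
\smallskip

The first application is of a known type, compare \cite{BSW}.

\begin{lem}\label{log}
If $Q\in B^t(K)$ and $Q_\varrho\neq0$, then $\log_\omega(Q)_\varrho\neq0$.
\end{lem}

\begin{proof}
The number in question is a non-zero multiple of the logarithm of $Q$ against an algebraic differential $\omega_\varrho$ on which $R$ acts through $\varrho$. Suppose that it vanishes. Then it vanishes on all of $RQ$. By the subgroup theorem, $\omega_\varrho$ restricts to zero on the identity component $B'$ of the Zariski closure of $RQ$.

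Let $M$ be the field factor of $R\otimes\Q$ through which $\varrho$ factors. The subvariety $B'$ is stable under $R$, and its $M$-part is non-zero because $Q_\varrho\neq0$. The $M$-part of $H_1(B^t(\C),\Q)$ has dimension one over $M$. So $B'$ contains the whole $M$-part of $B^t$, on which $\omega_\varrho$ is not zero. This is a contradiction.
\end{proof}

A local $p$-adic height is in general quadratic in logarithms. The idea of the next proof is to use, at each embedding, that one of the two group laws of the Poincar\'e biextension for which the quadratic term has no $\varrho$-component.

\begin{prop}\label{height}
Let $P\in B(K)$ and $Q\in B^t(K)$. If $h_p(P,Q)_\varrho=0$, then $h_\infty(P,Q)_\varrho=0$.
\end{prop}

\begin{proof}
We may pass to a finite extension $k$ of $K$ over which $B$ has good reduction everywhere, and we may replace $P$ and $Q$ by non-zero multiples. Let $\mathcal{P}$ be the Poincar\'e biextension over $\OO_k$, and let $(a_i)$ be a $\Z$-basis of $R$. We can arrange that $P$ and $Q$ lie in the formal groups at all places above $p$. As the class group of $k$ is finite, we can also arrange that there are points $x_i\in\mathcal{P}(\OO_k)$ above $(a_iP,Q)$. Write the idempotent of $\varrho$ in $R\otimes\Qb$ as $e_\varrho=\sum_i\beta_ia_i$ with $\beta_i\in\Qb$.

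Let $\tau$ run through the embeddings $k\to\Qb$. By \cite{MT}, the restriction of $\mathcal{P}^\tau$ to the product of the two ordinary formal groups has a unique splitting $s_\tau$ with values in $\Gm$. Likewise $\mathcal{P}^\tau(\C)$ has a unique continuous biadditive real function $n_\tau$ which extends $\log|\cdot|$ on $\C^\times$. The remaining places contribute nothing on integral points. Hence, up to non-zero rational factors,
\begin{equation}\label{local}
h_p(P,Q)_\varrho=\sum_{\tau,i}\beta_i\log_p s_\tau(x_i^\tau),\qquad h_\infty(P,Q)_\varrho=\sum_{\tau,i}\beta_i\, n_\tau(x_i^\tau).
\end{equation}

The de Rham homology of $B^\tau$ is free of rank one over $R\otimes\Qb$, and it is an extension of $\Lie B^\tau$ by the dual of $\Lie B^{t,\tau}$. So $e_\varrho$ annihilates one of these two Lie algebras.
\begin{itemize}
\item If $e_\varrho\Lie B^\tau=0$, let $\mathbb{G}_\tau$ be the restriction of $\mathcal{P}^\tau$ to $B^\tau\times\{Q^\tau\}$.
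\item Otherwise let $\mathbb{G}_\tau$ be its restriction to $\{P^\tau\}\times B^{t,\tau}$. In this case we regard $x_i^\tau$ as a point above $(P^\tau,a_iQ^\tau)$, using the canonical isomorphism $(a_i\times1)^*\mathcal{P}\cong(1\times a_i^t)^*\mathcal{P}$. By uniqueness, this isomorphism respects $s_\tau$ and $n_\tau$.
\end{itemize}
In both cases $\mathbb{G}_\tau$ is an extension of an abelian variety by $\Gm$, and the vector
\[u_\tau=\sum_i\beta_i\log x_i^\tau\in\Lie\mathbb{G}_\tau\otimes\Qb_p\]
has image zero in the Lie algebra of the abelian quotient. Thus $u_\tau\in\Lie\Gm\otimes\Qb_p=\Qb_p$.

The map $\log_p s_\tau$ is an analytic homomorphism on an open subgroup of $\mathbb{G}_\tau$ containing the $x_i^\tau$. It is therefore the composite of $\log$ with a $\Qb_p$-linear form which is the identity on $\Lie\Gm$. Any two such forms agree on $u_\tau$. So we may use instead a form $\lambda_\tau$ which is \emph{defined over $\Qb$}. Put
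\[\mathbb{G}=\prod_{\tau,i}\mathbb{G}_\tau,\qquad x=(x_i^\tau),\qquad \lambda=\sum_{\tau,i}\beta_i\,\lambda_\tau\circ\mathrm{pr}_{\tau,i}.\]
By \eqref{local} our hypothesis says that $\lambda(\log x)=0$. Hence $x$ lies in an algebraic subgroup $H$ with $\lambda(\Lie H)=0$.

Let $\mathbb{T}=\prod_{\tau,i}\Gm$ be the maximal torus of $\mathbb{G}$. The restriction of $\lambda$ to $\Lie\mathbb{T}$ is the vector $(\beta_i)_{\tau,i}\in X^*(\mathbb{T})\otimes\Qb$. Since it vanishes on $\Lie(H\cap\mathbb{T})$, it is a $\Qb$-linear combination of characters $m=(m_{\tau,i})$ which are trivial on $H\cap\mathbb{T}$. For such $m$ consider the continuous homomorphism
\[\sum_{\tau,i} m_{\tau,i}\,n_\tau\circ\mathrm{pr}_{\tau,i}:\mathbb{G}(\C)\to\R.\]
It equals $\log|m|$ on $\mathbb{T}(\C)$. On $H(\C)$ it therefore factors through the compact group $(H/(H\cap\mathbb{T}))(\C)$, and so it vanishes there. In particular it vanishes at $x$. By linearity $\sum\beta_i n_\tau(x_i^\tau)=0$, and \eqref{local} gives the claim.
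\end{proof}

\section{Non-vanishing of Hecke $L$-values}

\begin{thm}\label{finite}
For every non-zero ideal $\ff$ of $\OO_K$, all but finitely many finite order characters of $G(K(\ff p^\infty)/K)$ are regular.
\end{thm}

\begin{proof}
By \cite{Ro1}, $L(\psi\chi,s)$ vanishes to order at most one at $s=1$ for all but finitely many ring class characters $\chi$ of this group. So it suffices to show that $L(\psi\chi,1)=0$ for only finitely many other $\chi$.

These values are interpolated, up to non-zero factors, by the two-variable Katz measure \cite[II.4.14]{dS}. Monsky's theorem \cite{Mo} states that the finite order characters at which a non-zero Iwasawa function in two variables vanishes form the union of a finite set and finitely many cosets $\chi_0X$. Here $X$ is the group of finite order characters of some $\Z_p$-extension. Proposition \ref{lines} shows that every such coset consists of ring class characters. Applied to cyclotomic cosets, it also shows that no component of the measure is zero.
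\end{proof}

\begin{prop}\label{lines}
Let $\chi_0$ have finite order. Suppose that $L(\psi\chi_0\xi,1)=0$ for all finite order characters $\xi$ of a $\Z_p$-extension of $K$. Then this extension is the anticyclotomic one and $\chi_0$ is a ring class character.
\end{prop}

We first fix notation. Embed $K$ into $\Q_p$ by means of $\fp$. As $K$ has class number one, there is a primitive vector $(a,b)\in\Z_p^2$ such that the characters of order $q=p^n$ of the given extension are
\[\xi_t((\alpha))=\mathbf{e}\big(t\,\ell(\alpha)/q\big),\qquad \ell(\alpha)=\frac{a\log_p\alpha+b\log_p\bar\alpha}{p},\qquad t\in(\Z/q)^\times .\]
Here $\mathbf{e}$ is the standard character of $\Q_p/\Z_p$. Let $\lambda=\psi\chi_0N^{-1/2}$. We let $n$ tend to infinity, and implied constants may depend on $\lambda$, $p$, $a$ and $b$.

The theta series of $\mu=\lambda\xi_t$ has a level $D\ll q^2$ which does not depend on $t$. By our hypothesis and the functional equation, for every $X>0$,
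\begin{equation}\label{afe}
\sum_\fa\frac{\mu(\fa)}{\sqrt{N\fa}}\exp\Big(-\frac{2\pi N\fa}{X}\Big)+w(\mu)\sum_\fa\frac{\bar\mu(\fa)}{\sqrt{N\fa}}\exp\Big(-\frac{2\pi X N\fa}{D}\Big)=0,
\end{equation}
where $w(\mu)$ is the root number. We shall use the following twisting formula \cite[4.16]{De}. Let $\mu_1,\mu_2$ be characters of $\Q_p^\times$ with conductor exponents $f_1\geq 2f_2$ and $f_1\geq 2$, and let $y$ satisfy $\mu_1(1+x)=\mathbf{e}(yx)$ for $v_p(x)\geq f_1/2$. Then
\begin{equation}\label{twist}
\epsilon(\mu_1\mu_2)=\mu_2(y)^{-1}\epsilon(\mu_1).
\end{equation}

\begin{lem}\label{est}
Assume that $a+b\neq0$.
\begin{enumerate}
\item The mean of $w(\lambda\xi_t)\mathbf{e}(tu/q)$ over $t\in(\Z/q)^\times$ is $O(q^{-1/2})$, uniformly in $u\in\Z_p$.
\item For $1\leq Y\leq q^{3/4}$ there are $O(Y^{2/3})$ elements $\alpha\in\OO_K$ prime to $p$ with $|\alpha|\leq Y$ and $p\,\ell(\alpha)\equiv0 \bmod q$.
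\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $m=\lceil (n+1)/2\rceil$ and write $t=t_0+p^ms$. Apply \eqref{twist} to the local components of $\lambda\xi_{t_0}$ and $\xi_{p^ms}$ at the places above $p$ where $\xi_{t_0}$ ramifies. There $y$ is a fixed multiple of $t_0$. At all other places the twist is unramified. We obtain
\[w(\lambda\xi_t)=w(\lambda\xi_{t_0})\,\mathbf{e}\big(p^ms\,(u_n\pm\ell(t_0))/q\big),\]
with $u_n$ independent of $t_0$ and $s$. The mean over $s$ vanishes unless $\ell(t_0)=(a+b)\log_p(t_0)/p$ lies in one prescribed class modulo $p^{n-m}$. This happens for a proportion $O(q^{-1/2})$ of the $t_0$.

(2) If $ab=0$, the solutions lie in $p-1$ classes modulo an ideal of norm $q$. So there are $O(1+Y^2/q)$ of them, which suffices. Now let $ab\neq0$, and choose $m$ with $p^m\leq Y^{2/3}<p^{m+1}$, so that $p^{2m}\leq q$. The solutions occupy $O(p^m)$ classes modulo $p^m$. Fix a solution $\alpha_0$ in each of these classes. Any other solution has the form $\alpha_0+p^m\beta$ with $0<|\beta|\ll Y^{1/3}$ and
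\[a\beta/\alpha_0+b\bar\beta/\bar\alpha_0\equiv0\bmod p^m .\]
Given $\beta$, exactly divisible by $p^v$, this congruence leaves $O(p^v)$ possibilities for $\alpha_0/\bar\alpha_0$ modulo $p^m$. Since $a+b\neq0$ and $\alpha_0$ is a solution, it leaves $O(p^v)$ possibilities for $\alpha_0$. Hence the total number of solutions is
\[\ll p^m+\sum_{v\geq0}p^v\,(Y^{1/3}/p^v)^2\ll Y^{2/3}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{lines}]
\emph{The case $a+b\neq0$.} Fix $Y_0>p$, and let $\fd$ run through the squarefree products of primes of norm at most $Y_0^2$. Take \eqref{afe} with $X=q^{5/4}/N\fd$, multiply it by $\mu(\fd)N\fd^{-1/2}$ times the M\"obius function of $\fd$, and sum over $\fd$. The first sums combine to the first sum for $X=q^{5/4}$, restricted to ideals without prime factors of norm at most $Y_0^2$.

Now take the mean over $t$. The unit ideal contributes $1+o(1)$. Any other surviving ideal $(\alpha)$ has $|\alpha|>Y_0$ and $p\,\ell(\alpha)\equiv0\bmod q$. Those with $|\alpha|>q^{3/4}$ are negligible, and the others contribute $O(Y_0^{-1/3})$ by Lemma \ref{est}(2). By Lemma \ref{est}(1), the second sums contribute $O_{Y_0}(q^{-1/2}q^{3/8})$. Letting first $n$ and then $Y_0$ tend to infinity gives $1=0$. So this case does not occur.

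\emph{The case $a+b=0$.} We may take $(a,b)=(1,-1)$, and the $\xi_t$ are ring class characters. Let $\fc$ be the prime-to-$p$ part of the conductor of $\lambda$, and extend $\lambda$ by zero to ideals not prime to $p\fc$. Choose $r\geq1$ such that both components of $\lambda$ at $p$ are trivial on $1+p^r\Z_p$. The two components of $\xi_t$ at $p$ are inverse to each other and even, so the product of their root numbers is $1$. Therefore \eqref{twist} gives
\[w(\lambda\xi_t)=w_n\,\xi_t(\fc)\qquad\text{for }t\equiv1\bmod p^r,\]
with $|w_n|=1$. Passing to a subsequence, we may assume that $w_n\to w$.

Call an integral ideal \emph{reduced} if it is a product of split primes and has no rational integer factor greater than $1$. Every fractional ideal is uniquely the product of a reduced ideal and an ideal invariant under conjugation. Fix a reduced ideal $\fx=(x)$ prime to $p$, and let $\fx'$ be the reduced part of $\fc\fx^{-1}$. Take $X=\sqrt D$ in \eqref{afe}, multiply by $\xi_t(\fx)^{-1}$ and take the mean over $t\equiv1\bmod p^r$. An ideal $(\alpha)$ survives in the first sum only if
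\[\alpha\bar x\equiv\zeta\,\bar\alpha x\bmod p^{n-r}\Z_p\]
for some $\zeta\in\mu_{p-1}$. For each $\zeta$ this defines a lattice in $\OO_K$ of index $\gg q$.

Suppose that the congruence is not an equality. Taking the norm of $\alpha\bar x-\zeta\bar\alpha x$ shows that $|\alpha|\gg q^{\vartheta}$ for a fixed $\vartheta>0$. In each lattice, $O(Y^2/q)$ points of absolute value at most $Y$ lie off the line through a shortest vector. On that line either all points give equality, or there are $O(Yq^{-\vartheta})$ non-zero points of absolute value at most $Y$. So these terms contribute $O(q^{-1/2}+q^{-\vartheta}\log q)$.

Equality holds precisely for the ideals $\fx\,\mathfrak{r}\,(j)$, where $\mathfrak{r}$ is a squarefree product of ramified primes and $j\geq1$. Their contribution tends to $\lambda(\fx)N\fx^{-1/2}M$, where
\[M=L(1,\lambda_\Q)\prod_{\mathfrak{l}\text{ ramified}}\big(1+\lambda(\mathfrak{l})N\mathfrak{l}^{-1/2}\big),\qquad \lambda_\Q(j)=\lambda((j)).\]
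The Dirichlet character $\lambda_\Q$ is odd, because of the infinity type of $\lambda$. Hence $M$ is finite and non-zero. The second sum is treated in the same way, and we arrive at
\[\lambda(\fx)\,N\fx^{-1/2}M+w\,\bar\lambda(\fx')\,(N\fx')^{-1/2}\,\overline{M}=0 .\]
For $\fx=\OO_K$ this forces $\fx'=\OO_K$ and $M=-w\overline M$. In particular $\fc$ is invariant under conjugation, so that $\fx'=\bar\fx$ for every $\fx$. The identity now reads $\lambda(\fx)=\bar\lambda(\bar\fx)$. Thus $\lambda_\Q$ is trivial at almost all primes which split in $K$. Being odd, it is the quadratic character of $K$. The same is true of $\psi N^{-1/2}$, since $E$ is defined over $\Q$. So $\chi_0$ is trivial on the id\`eles of $\Q$, that is, it is a ring class character.
\end{proof}

\end{document}
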